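\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lsw}{\lambda_{\mathrm{SW}}}
\DeclareMathOperator{\ks}{ks}
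\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\title{Smooth $s$-cobordisms and pseudo-isotopies of flat 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A class $x\in H^2(M;\Z_2)$ on a closed smooth 4-manifold $M$ determines a smoothing of $M\times I$, and so a smooth $s$-cobordism from $M$ to itself which is topologically a product. We give examples in which this $s$-cobordism is not smoothly a product. In particular the smooth $s$-cobordism theorem fails for a flat 4-manifold, and for 4-manifolds carrying four other product geometries. The proof identifies the Kirby--Siebenmann obstruction of a topological pseudo-isotopy with the Rochlin invariant of a homotopy $S^1\times S^3$, on which we then find a symmetry. We also construct a smoothing of a flat 5-manifold whose projection to the circle is not homotopic to a smooth bundle with the expected fibre.
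\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a closed smooth 4-manifold and let $I=[0,1]$. A smooth \emph{$s$-cobordism} from $M$ to itself is a compact smooth 5-manifold bounded by two copies of $M$, each of which includes as a simple homotopy equivalence. We call it a \emph{product} if it is diffeomorphic to $M\times I$.

Smoothing theory supplies $s$-cobordisms on almost every $M$. For each
\[x\in H^2(M;\Z_2)\cong H^3(M\times I,M\times\partial I;\Z_2)\]
there is a smooth structure on $M\times I$, standard near the boundary, which differs from the standard structure by $x$. We write $W_x$ for the resulting smooth manifold. It is an $s$-cobordism, since it is homeomorphic to $M\times I$.

The problem of deciding whether such $s$-cobordisms are products goes back to Siebenmann \cite{Siebenmann}. He used Rochlin's theorem and smoothings of this kind on tori to show that the $s$-cobordism theorem fails in dimension 4 or 5, without being able to say in which; see also \cite{MS}. The smooth 5-dimensional theorem was later disproved by Donaldson \cite{Donaldson}, with quite different examples. We know of no earlier example of a $W_x$ which is not a product, nor of any non-product $s$-cobordism on a flat 4-manifold. Our main purpose is to provide both.

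\begin{restatable}{mainthm}{flatthm}\label{thm:flat}
Let $M$ be the closed orientable flat 4-manifold
\[M=(\R/\Z)^4\big/\big((a,b,c,d)\sim(a,b+\tfrac12,-c,-d)\big).\]
If $x\in H^2(M;\Z_2)$ is not the reduction of an integral class, then $W_x$ is not a product. This applies to $48$ of the $64$ classes $x$. Hence the smooth $s$-cobordism theorem fails for $M$.
\end{restatable}

The manifold in Theorem \ref{thm:flat} is a bielliptic surface, and is double covered by $T^4$. What we use about it is that it is a torus bundle over the Klein bottle, with monodromy of the following kind. Let $\Sigma$ be a closed connected orientable surface. We say that a diffeomorphism $\varphi$ of $\Sigma$ is a \emph{mirror map} if, for some embedding $\Sigma\subset S^3$, it extends to an orientation-reversing diffeomorphism of $S^3$ which preserves each side of $\Sigma$.

\begin{restatable}{mainthm}{bundlethm}\label{thm:bundle}
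Let $M$ be a closed orientable 4-manifold which fibres smoothly, with fibre $\Sigma$, over an aspherical surface $B$. Suppose that the monodromy along some loop in $B$ is isotopic to a mirror map. If $\langle x,[\Sigma]\rangle\neq0$, then $W_x$ is not a product.
\end{restatable}

The hypotheses can be met by manifolds with each of the geometries $\mathbb{E}^4$, $S^2\times\mathbb{E}^2$, $S^2\times\mathbb{H}^2$, $\mathbb{H}^2\times\mathbb{E}^2$ and $\mathbb{H}^2\times\mathbb{H}^2$; see Corollary \ref{cor:geometries}. Some of these have metrics of positive scalar curvature. We make no use of gauge theory on $M$ itself.

Both theorems are really statements about diffeomorphisms. A \emph{topological pseudo-isotopy} of $M$ is a homeomorphism $F$ of $M\times I$ which is the identity on $M\times0$. If its restriction $f$ to $M\times1$ is a diffeomorphism, then the first obstruction to smoothing $F$ relative to the boundary is a class $x(F)\in H^2(M;\Z_2)$, and a product structure on $W_x$ gives an $F$ with $x(F)=x$. Our second purpose is to restrict which classes arise in this way. We write $\rho$ for the Rochlin invariant of a homology $S^1\times S^3$.

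\begin{restatable}{mainthm}{pseudothm}\label{thm:pseudo}
Let $M$ be a closed orientable 4-manifold which fibres smoothly, with fibre $\Sigma$, over an aspherical surface $B$. Let $F$ be a topological pseudo-isotopy from the identity to a diffeomorphism of $M$.
\begin{enumerate}
\item There is a closed smooth 4-manifold $X\simeq S^1\times S^3$ with $\rho(X)=\langle x(F),[\Sigma]\rangle$.
\item If the monodromy along some loop in $B$ is isotopic to a mirror map, then $\langle x(F),[\Sigma]\rangle=0$.
\end{enumerate}
\end{restatable}

This should be compared with the situation in high dimensions. On a manifold of dimension at least 5, the PL $s$-cobordism theorem shows that every class in $H^2(-;\Z_2)$ is realised by a topological pseudo-isotopy ending at a PL homeomorphism. The mapping tori of such homeomorphisms give fake tori; see for example \cite[Section 2]{FG}. In dimension 4, Quinn's stable $s$-cobordism theorem \cite{Quinn} shows that every class is realised on $M\#^kS^2\times S^2$ for some $k$. By Theorem \ref{thm:pseudo}, the stabilisation cannot in general be omitted.

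Finally we give an application to fibring. Let $N_x$ be obtained by gluing the two ends of $W_x$ together by the identity. This is a smooth structure on the topological manifold $M\times S^1$.

\begin{restatable}{mainthm}{fibrethm}\label{thm:fibre}
Let $M$ and $x$ be as in Theorem \ref{thm:flat}. Then the projection $N_x\to S^1$, which is a topological bundle with fibre $M$, is not homotopic to a smooth bundle with fibre diffeomorphic to $M$.
\end{restatable}

We do not decide whether the $s$-cobordisms $W_x$ on $T^4$ are products. Part (1) of Theorem \ref{thm:pseudo} reduces that case to a conjecture about the Furuta--Ohta invariant; see Corollary \ref{cor:torus}. We also do not exclude, in Theorem \ref{thm:fibre}, a bundle whose fibre is an exotic copy of $M$.

The analytic input for our results is the integer lift $\lsw$ of the Rochlin invariant, due to Mrowka, Ruberman and Saveliev \cite{MRS}. The idea of showing that a Rochlin invariant vanishes by finding a symmetry which negates an integer lift is Casson's \cite{AM}. It also underlies Manolescu's disproof of the triangulation conjecture \cite{Manolescu}, and the recent proof of that theorem using $\lsw$ by Ruberman and Saveliev \cite{RS2}. The relevance of the Rochlin invariant of a homotopy $S^1\times S^3$ to surgery in dimension 4 is discussed in \cite{RS1}. Our contribution is the manifold $X$ of Theorem \ref{thm:pseudo}, and the observation that a covering transformation of $M$ supplies the symmetry.

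Other work on these obstructions has mostly been concerned with realising them. Galvin \cite{Galvin} realises the Casson--Sullivan invariant of homeomorphisms after stabilisation. Orson, Powell and Randal-Williams \cite{OPRW} construct diffeomorphisms which are topologically but not smoothly pseudo-isotopic to the identity, and Krannich and Kupers \cite{KK} construct diffeomorphisms which are homotopic but not pseudo-isotopic to the identity. Exotic pairs of closed aspherical 4-manifolds were found by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}; their examples come from the reflection group trick and are not flat.

\begin{convention}
We orient $M$ once and for all. Topological pseudo-isotopies are taken to be products near $M\times\partial I$, which can be arranged by adding collars. The letter $\Sigma$ always denotes a closed connected orientable surface.
\end{convention}

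\section{Background}\label{sec:background}

We collect the facts from smoothing theory that we need, define the class $x(F)$, and express the Rochlin invariant of a homotopy $S^1\times S^3$ as a Kirby--Siebenmann number.

\subsection{Smoothing theory}\label{subsec:smoothing}

Our reference is \cite[Essay IV]{KS}. The space $B\mathrm{PL}$ is the homotopy fibre of a map $B\mathrm{Top}\to K(\Z_2,4)$. Let $Y$ be a topological manifold. A smooth structure on an open subset of $Y$ therefore gives a null-homotopy, over that subset, of the composite
\[Y\longrightarrow B\mathrm{Top}\longrightarrow K(\Z_2,4),\]
where the first map classifies the stable tangent microbundle. Thus a smooth structure near a closed subset $C\subset Y$ defines a class
\[\ks(Y,C)\in H^4(Y,C;\Z_2),\]
and two smooth structures $\cS,\cS'$ on $Y$ which agree near $C$ have a \emph{difference class}
\[d(\cS,\cS')\in H^3(Y,C;\Z_2).\]
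We use the following properties. The first two are formal consequences of the definitions.

\begin{enumerate}[(S1)]
\item Difference classes are additive: $d(\cS,\cS'')=d(\cS,\cS')+d(\cS',\cS'')$. Both $d$ and $\ks$ are natural under local homeomorphisms, and are unchanged on taking the product with $\R$.
\item Suppose that $Y$ is the union of open sets $U$ and $U'$, with smooth structures $\cS$ and $\cS'$ which agree near $\partial Y$. Then $\ks(Y,\partial Y)$ is the image under the Mayer--Vietoris coboundary of the difference class of $\cS$ and $\cS'$ on $U\cap U'$, taken relative to $\partial Y$.
\item If $(Y,\cS)$ is a compact smooth 5-manifold, then each class in $H^3(Y,\partial Y;\Z_2)$ equals $d(\cS,\cS')$ for some smooth structure $\cS'$ agreeing with $\cS$ near $\partial Y$.
\item If $V$ is a closed topological spin 4-manifold, then $\sign(V)\equiv 8\langle\ks(V),[V]\rangle \pmod{16}$.
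\end{enumerate}
Property (S3) is the Kirby--Siebenmann classification of PL structures, together with the fact that $\mathrm{PL}/\mathrm{O}$ is 6-connected. For (S4) see \cite[Section 10.2B]{FQ}.

\subsection{The \texorpdfstring{$s$}{s}-cobordisms \texorpdfstring{$W_x$}{Wx} and the class \texorpdfstring{$x(F)$}{x(F)}}

Let $\cS$ be the product structure on $M\times I$, and let $e$ generate $H^1(I,\partial I;\Z_2)$.

\begin{definition}
For $x\in H^2(M;\Z_2)$, use (S3) to choose a smooth structure $\cS_x$ on $M\times I$, standard near the boundary, with $d(\cS,\cS_x)=x\times e$. We set $W_x=(M\times I,\cS_x)$. Our results hold for every such choice.
\end{definition}

\begin{definition}
Let $F$ be a topological pseudo-isotopy from the identity to a diffeomorphism of $M$. The structures $\cS$ and $F^*\cS$ agree near the boundary, and we define $x(F)\in H^2(M;\Z_2)$ by
\[d(\cS,F^*\cS)=x(F)\times e.\]
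\end{definition}

\begin{lemma}\label{lem:product}
If $W_x$ is a product, then $x=x(F)$ for some topological pseudo-isotopy $F$ from the identity to a diffeomorphism of $M$.
\end{lemma}

\begin{proof}
Let $F\colon M\times I\to W_x$ be a diffeomorphism. After reflecting $I$ if necessary, it preserves $M\times0$. After precomposing with a diffeomorphism of the form $g\times\mathrm{id}_I$, it is the identity there. By uniqueness of collars we may assume that it is a product near both ends.

Regard $F$ as a homeomorphism of $M\times I$. It is a topological pseudo-isotopy ending at a diffeomorphism, and $F^*\cS_x=\cS$. Since $F$ is homotopic to the identity as a map of pairs, (S1) gives
\[d(\cS,F^*\cS)=d(F^*\cS_x,F^*\cS)=F^*(x\times e)=x\times e.\qedhere\]
\end{proof}

\subsection{The Rochlin invariant of a homology \texorpdfstring{$S^1\times S^3$}{S1xS3}}\label{subsec:rochlin}

Let $X$ be a closed oriented smooth 4-manifold with the integral homology of $S^1\times S^3$, and let $\alpha$ generate $H^1(X;\Z)$. Choose a connected oriented hypersurface $Y\subset X$ dual to $\alpha$. The two spin structures on $X$ induce the same spin structure on $Y$. If $Q$ is a compact smooth spin 4-manifold bounded by $Y$, then the \emph{Rochlin invariant} of $X$ is
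\[\rho(X)=\sign(Q)/8 \pmod 2.\]
It is independent of the choices; see \cite{MRS}.

The next proposition is a version of the familiar relation between the Rochlin and Kirby--Siebenmann invariants. We include the proof.

\begin{proposition}\label{prop:rochlin}
Let $Z$ be a compact topological cobordism from $S^3\times S^1$ to a closed smooth 4-manifold $X$, such that both ends include as homotopy equivalences. Let $\alpha$ generate $H^1(Z;\Z)$. Then
\[\rho(X)=\langle\ks(Z,\partial Z)\cup\alpha,[Z]\rangle\in\Z_2.\]
\end{proposition}

\begin{proof}
Choose $Y\subset X$ and $Q$ as above. Represent $\alpha$ by a map $a\colon Z\to S^1$ which is smooth near $\partial Z$, and for which $a^{-1}(1)$ meets the two ends transversely in $S^3\times1$ and $Y$. By topological transversality \cite[Section 9.5]{FQ}, we may assume that $V=a^{-1}(1)$ is a bicollared topological 4-manifold. It has a spin structure, since $Z$ does, and by (S1)
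\[\langle\ks(V,\partial V),[V]\rangle=\langle\ks(Z,\partial Z)\cup\alpha,[Z]\rangle.\]

We claim that $\sign(V)=0$. Lift $a$ to a map $\widetilde a\colon\widetilde Z\to\R$ on the infinite cyclic cover, and identify $V$ with $\widetilde a^{-1}(0)$. It divides $\widetilde Z$ into two halves $\widetilde Z_+$ and $\widetilde Z_-$. Let $K_\pm$ be the kernel of $H_2(V;\Q)\to H_2(\widetilde Z_\pm;\Q)$. The intersection form of $V$ vanishes on each of $K_+$ and $K_-$, because $V$ lies in the boundary of the 5-manifold $\widetilde Z_\pm$. Since $\widetilde Z\simeq S^3$, the Mayer--Vietoris sequence shows that
\[H_2(V;\Q)\longrightarrow H_2(\widetilde Z_+;\Q)\oplus H_2(\widetilde Z_-;\Q)\]
is surjective, so $K_++K_-=H_2(V;\Q)$. A symmetric form which is spanned by two isotropic subspaces has signature zero, which proves the claim.

Now cap off $V$ with $B^4$ and $Q$. The result is a closed topological spin 4-manifold of signature $\pm\sign(Q)$. The caps are smooth, so its Kirby--Siebenmann number is that of $(V,\partial V)$. The proposition follows from (S4).
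\end{proof}

\section{Review of the invariant \texorpdfstring{$\lsw$}{lambda SW} of Mrowka, Ruberman and Saveliev}\label{sec:mrs}

In this section we recall the definition of $\lsw$, and determine how it depends on the generator of $H^1(X;\Z)$.

\subsection{Definition of \texorpdfstring{$\lsw$}{lambda SW}}

Let $X$, $\alpha$, $Y$ and $Q$ be as in Section \ref{subsec:rochlin}. Choose a metric $g$ on $X$ and a perturbation $\beta\in\Omega^1(X;i\R)$. For a generic pair $(g,\beta)$, called \emph{regular}, the Seiberg--Witten moduli space $\cM(X,g,\beta)$ is a compact 0-manifold without reducibles. Regularity makes no reference to $\alpha$. The class $\alpha$ is a homology orientation of $X$, and so determines a signed count $\#_\alpha\cM(X,g,\beta)$.

A lift of $Y$ divides the infinite cyclic cover $\widetilde X$ into two halves. Let $\widetilde X_+$ be the half towards which $\alpha$ increases, and $\widetilde X_-$ the other. Form the spin manifold with a periodic end
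\[Q_+=Q\cup_Y\widetilde X_+,\]
and extend the lifts of $g$ and $\beta$ over $Q$. For a regular pair, the perturbed Dirac operator $D^+(Q_+)=D^+(Q_+,g)+\beta$ is Fredholm from $L^2_1$ to $L^2$. The quantity
\[w(X,\alpha,g,\beta)=\ind_{\C}D^+(Q_+)+\sign(Q)/8\]
does not depend on $Y$, on $Q$ or on the extensions. These facts are proved in \cite[Sections 2 and 3]{MRS}.

\begin{theorem}[{\cite[Theorem A]{MRS}}]\label{thm:mrs}
The number
\[\lsw(X,\alpha)=\#_\alpha\cM(X,g,\beta)-w(X,\alpha,g,\beta)\]
is independent of the regular pair $(g,\beta)$, and reduces modulo 2 to $\rho(X)$.
\end{theorem}

In particular $\lsw(X,\alpha)$ is preserved by orientation-preserving diffeomorphisms which respect the chosen generators.

\subsection{Reversing the generator}

We now replace $\alpha$ by $-\alpha$, keeping the orientation of $X$ fixed. When $X$ is the product of a circle and a homology sphere, the following formula corresponds to the fact that the Casson invariant changes sign with the orientation.

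\begin{proposition}\label{prop:reverse}
We have $\lsw(X,-\alpha)=-\lsw(X,\alpha)$.
\end{proposition}

\begin{proof}
We use the same regular pair for both generators. Reversing the homology orientation reverses the orientation of the moduli space, so $\#_{-\alpha}\cM=-\#_\alpha\cM$. It remains to show that $w$ also changes sign.

The hypersurface $-Y$ is dual to $-\alpha$ and bounds $-Q$. So $w(X,-\alpha,g,\beta)$ may be computed on
\[Q_-=\widetilde X_-\cup_Y(-Q).\]
Choose the extensions of $g$ and $\beta$ so that, in both $Q_+$ and $Q_-$, they agree on a bicollar of $Y$ with those of $\widetilde X$. Cutting $Q_+$ and $Q_-$ along $Y$ and exchanging the pieces produces $\widetilde X$ and the closed manifold $Q\cup_Y(-Q)$. The operator $D^+(\widetilde X)$ is Fredholm, as one sees by patching together parametrices for $D^+(Q_+)$ and $D^+(Q_-)$. The excision principle for indices gives
\[\ind_\C D^+(Q_+)+\ind_\C D^+(Q_-)=\ind_\C D^+(\widetilde X)+\ind_\C D^+\big(Q\cup_Y(-Q)\big).\]

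The last term vanishes by the index theorem, since a double has signature zero. The kernel of $D^+(\widetilde X)$ is a finite-dimensional space of $L^2$ spinors on which the covering translation acts unitarily. An eigenvector for this action would have periodic pointwise norm, which is impossible for a non-zero $L^2$ spinor. Hence the kernel is zero. The same argument applies to the adjoint, so $\ind_\C D^+(\widetilde X)=0$. Since also $\sign(Q)+\sign(-Q)=0$, we conclude that $w(X,\alpha,g,\beta)+w(X,-\alpha,g,\beta)=0$.
\end{proof}

\begin{corollary}\label{cor:symmetric}
If $X$ has an orientation-preserving diffeomorphism $\Phi$ with $\Phi^*\alpha=-\alpha$, then $\rho(X)=0$.
\end{corollary}

\begin{proof}
We have $\lsw(X,\alpha)=\lsw(X,\Phi^*\alpha)=-\lsw(X,\alpha)$. Hence $\lsw(X,\alpha)=0$, and Theorem \ref{thm:mrs} applies.
\end{proof}

\section{The homotopy \texorpdfstring{$S^1\times S^3$}{S1xS3} associated to a diffeomorphism}\label{sec:construction}

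Throughout this section, $M\to B$ and $F$ are as in Theorem \ref{thm:pseudo}, and $f=F|_{M\times1}$. Our plan is to pass to a cover diffeomorphic to $\Sigma\times\C$, and to take the region between a large copy of $\Sigma\times S^1$ and the image under $f$ of a small one. We then insert this region into $S^3\times S^1$.

\subsection{Construction of \texorpdfstring{$X$}{X}}\label{subsec:X}

Let $\widehat M\to M$ be the regular cover obtained by pulling back the universal cover of $B$. It is a $\Sigma$-bundle over a plane. Fix a diffeomorphism of that plane with $\C$, and a trivialisation
\[\widehat M=\Sigma\times\C.\]
There is a unique lift $\widehat F$ of $F$ to a homeomorphism of $\widehat M\times I$ which is the identity on $\widehat M\times0$. By uniqueness it commutes with all covering transformations. Its restriction to $\widehat M\times1$ is a diffeomorphism $\widehat f$.

Fix also an embedding $\Sigma\subset S^3$, and write
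\[S^3=H\cup(\Sigma\times[0,1])\cup H',\]
where $H$ and $H'$ are the two components of the exterior of $\Sigma$. Identify $\partial H$ and $\partial H'$ with $\Sigma$.

For $s\in[0,1]\subset\C$, let $D_s$ and $D'_s$ be the closed discs with centre $s$ and radii $1$ and $r$ respectively. By compactness we can choose $r$ so large that
\begin{equation}\label{eq:nested}
\widehat F(\Sigma\times D_s\times I)\subset\Sigma\times\Int D'_s\times I\quad\text{for all }s\in[0,1].
\end{equation}
The compact smooth 4-manifold
\[E_s=(\Sigma\times D'_s)\setminus\widehat f(\Sigma\times\Int D_s)\]
has two boundary components. Regarding $S^1$ as the unit circle in $\C$, we parametrise them by
\[i_s,j_s\colon\Sigma\times S^1\to\partial E_s,\qquad i_s(p,\theta)=\widehat f(p,s+\theta),\qquad j_s(p,\theta)=(p,s+r\theta).\]

\begin{definition}\label{def:X}
Let
\[X_s=(H\times S^1)\cup_{i_s}E_s\cup_{j_s}(H'\times S^1),\]
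oriented so that $E_s$ has the orientation of $\widehat M$. We set $X=X_0$.
\end{definition}

The manifolds $X_s$ with $s\neq0$ are not needed until Section \ref{sec:symmetry}. If $\widehat f$ is the identity, then $E_0$ is the product of $\Sigma$ with an annulus, and $X=S^3\times S^1$.

\subsection{A topological cobordism to \texorpdfstring{$S^3\times S^1$}{S3xS1}}

We repeat the construction with $\widehat F$ in place of $\widehat f$. Write $D=D_0$ and $D'=D'_0$, and let
\[\cE=(\Sigma\times D'\times I)\setminus\widehat F(\Sigma\times\Int D\times I).\]
This is a compact topological 5-manifold. It has an inner side $J=\widehat F(\Sigma\times\partial D\times I)$ and an outer side $\Sigma\times\partial D'\times I$. Attach $H\times S^1\times I$ to the inner side using $\widehat F$, and $H'\times S^1\times I$ to the outer side using $j_0\times\mathrm{id}_I$. The result,
\[Z=(H\times S^1\times I)\cup\cE\cup(H'\times S^1\times I),\]
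is a topological cobordism from $S^3\times S^1$ to $X$.

\begin{lemma}\label{lem:hcob}
Both ends of $Z$ include as homotopy equivalences. In particular $X\simeq S^1\times S^3$.
\end{lemma}

\begin{proof}
The space
\[\widehat F\big(\Sigma\times(\C\setminus\Int D)\times I\big)=\cE\cup\big(\Sigma\times(\C\setminus\Int D')\times I\big)\]
deformation retracts onto $J$, by the description on the left. It also deformation retracts onto $\cE$, by the description on the right. Hence $J\subset\cE$ is a homotopy equivalence.

For $t\in\{0,1\}$, let $\cE^t$ and $J^t$ be the parts of $\cE$ and $J$ in $\widehat M\times t$. The same argument shows that $J^t\subset\cE^t$ is a homotopy equivalence. So is $J^t\subset J$, and therefore so is $\cE^t\subset\cE$. Thus the inclusion of either end of $Z$ is a homotopy equivalence on each of the three pieces, and on each of the two hypersurfaces along which they are glued. It is therefore a homotopy equivalence.
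\end{proof}

Let $\alpha\in H^1(Z;\Z)$ be the generator which restricts on $S^3\times S^1$ to the class of the $S^1$ factor. It takes the value $1$ on the circles $p\times S^1$ in $H\times S^1\times t$, for every $t$. We use the same letter for its restriction to $X$.

\subsection{Calculation of the Rochlin invariant}

\begin{proposition}\label{prop:calculation}
We have $\rho(X)=\langle x(F),[\Sigma]\rangle$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hcob} and Proposition \ref{prop:rochlin}, it suffices to evaluate $\ks(Z,\partial Z)\cup\alpha$. Choose $\varepsilon>0$ so that $\widehat F$ carries
\[O=\Sigma\times\{z\in\C : 1<|z|<1+\varepsilon\}\times I\]
into $\cE$, away from the outer side. We cover $Z$ by the open sets
\[U=(H\times S^1\times I)\cup\widehat F(O)\qquad\text{and}\qquad U'=Z\setminus(H\times S^1\times I).\]
Give $U$ the product smooth structure, using $\widehat F$ to identify $\widehat F(O)$ with an external collar of $\partial H\times S^1\times I$. Give $U'$ the smooth structure induced from $\widehat M\times I$ and $H'\times S^1\times I$. These structures agree near $\partial Z$, where $\widehat F$ is a diffeomorphism, and they induce the given smooth structures on $S^3\times S^1$ and $X$.

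Identify $U\cap U'$ with $O$ by means of $\widehat F$. The two structures become the standard structure and its pullback under $\widehat F$. By (S1), their difference class $d$ is the pullback of $x(F)\times e$ along $O\to M\times I$. Since the annulus is null-homotopic in $\C$, this map is homotopic, as a map of pairs, to the projection $O\to\Sigma\times I$ followed by the inclusion of a fibre.

The hypersurface $\Sigma\times\{|z|=1+\varepsilon/2\}\times I$ lies in $O$, and it separates $Z\setminus U$ from $Z\setminus U'$. So by (S2),
\begin{align*}
\langle\ks(Z,\partial Z)\cup\alpha,[Z]\rangle&=\langle d\cup\alpha,[\Sigma\times S^1\times I]\rangle\\
&=\langle x(F),[\Sigma]\rangle\,\langle\alpha,[S^1]\rangle\,\langle e,[I]\rangle=\langle x(F),[\Sigma]\rangle.\qedhere
\end{align*}
\end{proof}

\section{The symmetry of \texorpdfstring{$X$}{X}}\label{sec:symmetry}

Suppose now that the monodromy along a loop $\gamma$ in $B$ is isotopic to a mirror map $\varphi$. The construction of $X$ involved a trivialisation of $\widehat M$ and an embedding $\Sigma\subset S^3$. We begin by adapting both to $\varphi$.

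\subsection{Choice of coordinates}

A mirror map reverses the orientation of $\Sigma$. Since $M$ is orientable, $\gamma$ must reverse the orientation of $B$. The group $\pi_1B$ is torsion free, so the cover of $B$ corresponding to $\langle\gamma\rangle$ is a non-orientable open surface with infinite cyclic fundamental group. It is therefore an open M\"obius band, which we identify with
\[\C/(z\sim\overline z+1).\]
A smooth bundle over the M\"obius band is determined by its monodromy along the core. Hence we can choose the trivialisation $\widehat M=\Sigma\times\C$ so that
\[T(p,z)=(\varphi(p),\overline z+1)\]
is a covering transformation of $\widehat M\to M$. It preserves orientation and commutes with $\widehat f$.

For the embedding $\Sigma\subset S^3$ we take one for which $\varphi$ extends to a diffeomorphism $R$ of $S^3$ as in the definition of a mirror map. By uniqueness of collars we may assume that $R$ is $\varphi\times\mathrm{id}$ on $\Sigma\times[0,1]$. Then $R$ preserves $H$ and $H'$, and restricts to $\varphi$ on their boundaries.

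\subsection{Construction of the symmetry}

\begin{proposition}\label{prop:symmetry}
With these choices, $X$ has an orientation-preserving diffeomorphism $\Phi$ such that $\Phi^*\alpha=-\alpha$.
\end{proposition}

\begin{proof}
We construct two diffeomorphisms from $X_0$ to $X_1$.

The map $z\mapsto\overline z+1$ carries $D_0$ to $D_1$ and $D'_0$ to $D'_1$. Since $T$ commutes with $\widehat f$, it follows that $T(E_0)=E_1$. On the boundary we have
\[T\circ i_0(p,\theta)=\widehat f(\varphi(p),1+\overline\theta)=i_1(\varphi(p),\overline\theta),\qquad T\circ j_0(p,\theta)=j_1(\varphi(p),\overline\theta).\]
So $T|_{E_0}$ extends to a diffeomorphism $\Phi_1\colon X_0\to X_1$, given on $H\times S^1$ and $H'\times S^1$ by
\[(y,\theta)\longmapsto(R(y),\overline\theta).\]

By \eqref{eq:nested}, the embeddings $i_s$ and $j_s$ have disjoint images for every $s\in[0,1]$. The isotopy extension theorem gives an ambient isotopy $\Psi_s$ of $\widehat M$, starting at the identity, with $\Psi_s\circ i_0=i_s$ and $\Psi_s\circ j_0=j_s$. It carries $E_0$, the region between the two hypersurfaces, to $E_s$. So $\Psi_1|_{E_0}$ extends by the identity on $H\times S^1$ and $H'\times S^1$ to a diffeomorphism $\Phi_2\colon X_0\to X_1$. As usual, we adjust the maps in collars to make them smooth across the gluing hypersurfaces.

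Let $\Phi=\Phi_2^{-1}\circ\Phi_1$. It preserves orientation, because $T$ and $\Psi_1$ do. The group $H_1(X;\Z)$ is generated by a circle $y\times S^1\subset H\times S^1$, and $\Phi$ sends this to $R(y)\times S^1$ with the opposite orientation. As $H$ is connected, $\Phi^*\alpha=-\alpha$.
\end{proof}

We can now prove our restriction on pseudo-isotopies.

\pseudothm*

\begin{proof}
Part (1) follows from Lemma \ref{lem:hcob} and Proposition \ref{prop:calculation}, which hold for any choice of trivialisation and embedding. For part (2), make these choices as in this section. Then $\rho(X)=0$ by Proposition \ref{prop:symmetry} and Corollary \ref{cor:symmetric}.
\end{proof}

\section{\texorpdfstring{$s$}{s}-cobordisms versus products}\label{sec:applications}

\subsection{\texorpdfstring{$s$}{s}-cobordisms of surface bundles}

\bundlethm*

\begin{proof}
If $W_x$ were a product, then Lemma \ref{lem:product} would give a topological pseudo-isotopy $F$, ending at a diffeomorphism, with $x(F)=x$. This contradicts Theorem \ref{thm:pseudo}(2).
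\end{proof}

\begin{corollary}\label{cor:geometries}
For each of the geometries $\mathbb{E}^4$, $S^2\times\mathbb{E}^2$, $S^2\times\mathbb{H}^2$, $\mathbb{H}^2\times\mathbb{E}^2$ and $\mathbb{H}^2\times\mathbb{H}^2$, there is a closed orientable 4-manifold $M$ with that geometry and a smooth $s$-cobordism from $M$ to itself which is not a product.
\end{corollary}

\begin{proof}
Let $\Sigma\subset S^3$ be a surface of any genus which is invariant under a linear reflection of $S^3$, and which meets the fixed sphere transversely in a non-empty set. The reflection preserves both sides of $\Sigma$, so it restricts to a mirror map $\varphi$. Let $B$ be a closed non-orientable surface other than $\mathbb{RP}^2$, and let $B'$ be its orientation cover, with involution $\iota$. Set
\[M=(\Sigma\times B')/(\varphi\times\iota).\]
This is an orientable $\Sigma$-bundle over $B$, with monodromy $\varphi$ along every orientation-reversing loop. A fixed point of $\varphi$ gives a section, whose mod 2 Poincar\'e dual $x$ satisfies $\langle x,[\Sigma]\rangle=1$. By Theorem \ref{thm:bundle}, $W_x$ is not a product.

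Both $\Sigma$ and $B'$ have invariant metrics of constant curvature. Varying $\Sigma$ and $B$ gives the five geometries.
\end{proof}

\subsection{\texorpdfstring{$s$}{s}-cobordisms of a flat 4-manifold}

\flatthm*

\begin{proof}
The coordinate $a$ splits off, so that $M=S^1\times G$, where $G$ is the mapping torus of $-\mathrm{id}$ on the $(c,d)$-torus. We have $H_2(G;\Z)=\Z$ and $H_1(G;\Z)=\Z\oplus\Z_2^2$, with torsion generated by the circles in the $c$ and $d$ directions. Hence
\[H_1(M;\Z)\cong\Z^2\oplus\Z_2^2,\qquad H_2(M;\Z)\cong\Z^2\oplus\Z_2^2.\]
The torsion of $H_2(M;\Z)$ is generated by the $(a,c)$-torus $\Sigma_c$ and the $(a,d)$-torus $\Sigma_d$.

By the universal coefficient theorem, $H^2(M;\Z_2)\cong\Z_2^6$, and a class $x$ is the reduction of an integral class if and only if it vanishes on the torsion of $H_2(M;\Z)$. So there are $16$ such classes, and each of the other $48$ is non-zero on $\Sigma_c$ or on $\Sigma_d$.

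The map $(a,b,c,d)\mapsto(b,d)$ makes $M$ a bundle with fibre $\Sigma_c$ over the Klein bottle
\[(\R/\Z)^2\big/\big((b,d)\sim(b+\tfrac12,-d)\big).\]
The monodromy along the loop $d=0$ is $(a,c)\mapsto(a,-c)$. This is a mirror map, since it is the restriction to the Clifford torus of the reflection $(z_1,z_2)\mapsto(z_1,\overline{z_2})$ of $S^3\subset\C^2$. Exchanging $c$ and $d$ gives a similar bundle with fibre $\Sigma_d$. In either case Theorem \ref{thm:bundle} applies.
\end{proof}

\subsection{Fibring over the circle}

We use two rigidity theorems for a closed flat manifold $P$. By Bieberbach's theorem, every self-homotopy equivalence of $P$ is homotopic to an affine diffeomorphism. If $\dim P\geq4$, then homotopic homeomorphisms of $P$ are topologically pseudo-isotopic. This is the topological rigidity of $P\times I$ relative to its boundary; see \cite{FJ}.

\fibrethm*

\begin{proof}
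Let $\cS$ be the product structure on $M\times S^1$, let $\cS'$ be the structure of $N_x$, and let $u$ generate $H^1(S^1;\Z_2)$. By construction, $d(\cS,\cS')=x\times u$.

Suppose that there is a smooth bundle as in the statement. The fundamental group of its fibre is the subgroup $\pi_1M\leqslant\pi_1M\times\Z$. By Bieberbach's theorem, we can identify the fibre with $M$ in such a way that its inclusion is homotopic to the standard inclusion of $M$. We obtain a diffeomorphism $k$ from a mapping torus
\[M_f=(M\times I)/\big((m,0)\sim(f(m),1)\big)\]
to $N_x$. Conjugation by any element of $\pi_1M\times\Z$ is an inner automorphism of $\pi_1M$, so the diffeomorphism $f$ is homotopic to the identity. Hence there is a topological pseudo-isotopy $F$ from the identity to $f$. It descends to a homeomorphism $F'\colon M\times S^1\to M_f$.

Consider the homeomorphism $h=k\circ F'$ of $M\times S^1$. Since $k$ is a diffeomorphism, $h^*\cS'$ is the pullback under $F'$ of the smooth structure of $M_f$. Thus
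\[d(\cS,h^*\cS')=x(F)\times u.\]

We now compute the same class in a second way. By the two rigidity theorems, applied to $M\times S^1$, the homeomorphism $h$ is topologically pseudo-isotopic to a diffeomorphism. The absolute difference class of this pseudo-isotopy, in $H^3(M\times S^1\times I;\Z_2)$, restricts to $d(\cS,h^*\cS)$ at one end and to zero at the other. So $d(\cS,h^*\cS)=0$. Moreover $h$ preserves $1\times u$, and its restriction to $M$ is homotopic to the inclusion, so $h^*(x\times u)=x\times u$. By (S1),
\[d(\cS,h^*\cS')=d(\cS,h^*\cS)+h^*d(\cS,\cS')=x\times u.\]

It follows that $x(F)=x$. We saw in the proof of Theorem \ref{thm:flat} that $x$ is non-zero on $\Sigma_c$ or $\Sigma_d$, and so this contradicts Theorem \ref{thm:pseudo}(2).
\end{proof}

\subsection{\texorpdfstring{$s$}{s}-cobordisms of \texorpdfstring{$T^4$}{T4}}

No covering transformation of a cover of $T^4$ reverses the orientation of a 2-torus, so the argument of Section \ref{sec:symmetry} is not available. The first part of Theorem \ref{thm:pseudo} still gives the following conditional statement.

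\begin{corollary}\label{cor:torus}
If $W_x$ is a product for some non-zero $x\in H^2(T^4;\Z_2)$, then there is a closed smooth 4-manifold $X\simeq S^1\times S^3$ with $\rho(X)\neq0$.
\end{corollary}

\begin{proof}
The class $x$ is non-zero on some coordinate 2-torus, and this is the fibre of a projection $T^4\to T^2$. Apply Lemma \ref{lem:product} and Theorem \ref{thm:pseudo}(1).
\end{proof}

The Furuta--Ohta invariant \cite{FO} counts irreducible $\mathrm{SU}(2)$ representations of the fundamental group, and so vanishes for a homotopy $S^1\times S^3$. It is conjectured to reduce modulo 2 to $\rho$; see \cite{RS1}. By Corollary \ref{cor:torus}, that conjecture implies that on $T^4$ no $W_x$ with $x\neq0$ is a product.

\end{document}
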